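\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\CP}{\mathbf CP^1}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\begin{document}
\title{Weak and strong symplectic fillability of\\ torus bundles in all odd dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every $T^{2n}$--bundle over the circle with linear symplectic monodromy carries infinitely many non-isotopic contact structures that have a weak symplectic filling but no strong one. Moreover, its fibration is a $C^0$--limit of weakly fillable contact structures. The case $n=1$ is due to Ding and Geiges.
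\end{abstract}

\section{Introduction}

Let $M$ be an oriented manifold of dimension $2n+1$. By a {\it contact structure} on $M$ we mean a cooriented hyperplane field $\xi=\ker\alpha$ with $\alpha\wedge(d\alpha)^n>0$. For a closed $2$--form $\omega$ on $M$ write
\[ \omega_\tau=(1-\tau)\,\omega+\tau\,d\alpha .\]
Following Massot, Niederkr\"uger and Wendl~\cite{MNW}, we say that $\omega$ {\it dominates} $\xi$ if $\alpha\wedge\omega_\tau^n>0$ for all $\tau\in[0,1]$. This is an open condition, and it does not depend on the choice of~$\alpha$. For $n=1$ it says that $\omega|_\xi>0$.

\begin{defn}
Let $(W,\omega)$ be a compact symplectic manifold with oriented boundary~$M$.

(a) It is a {\it weak filling} of $(M,\xi)$ if $\omega|_{TM}$ dominates~$\xi$. We call $[\omega|_{TM}]\in H^2(M;\R)$ the {\it class} of the filling.

(b) It is a {\it strong filling} if $\omega|_{TM}=d\alpha$ for a contact form $\alpha$ defining~$\xi$.
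\end{defn}

A strong filling is a weak filling of class zero. Conversely, a weak filling of class zero can be made strong by adding a collar (Proposition~\ref{collar}).

For $A\in\SL_{2n}(\Z)$, let $T_A$ be the mapping torus obtained from $T^{2n}\times\R$, where $T^{2n}=\R^{2n}/\Z^{2n}$, by identifying $(\mathbf x,t)$ with $(A\mathbf x,t+1)$. We call $A$ {\it symplectic} if it preserves some nondegenerate alternating form $\omega$ on~$\R^{2n}$. This includes all of $\Sp_{2n}(\Z)$, and hence all of $\SL_2(\Z)$. The form $\omega$ descends to a closed $2$--form on $T_A$, and $\omega^n\wedge dt$ defines our orientation.

The first weakly, but not strongly fillable contact structures were found by Eliashberg~\cite{El96} on~$T^3$. For every $A\in\SL_2(\Z)$, Ding and Geiges~\cite{DG} showed that the tight contact structures $\zeta_k$, $k\ge0$, on $T_A$ studied by Giroux~\cite{Gi99} are weakly fillable, and that almost all of them have no strong filling. By work of Gay~\cite{Gay}, none with $k\geq1$ has a strong filling. The remaining structure $\zeta_0$ is treated in \cite{GL,DL,LMM,MRW}.

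Five-dimensional examples appeared in~\cite{MNW}. Bowden, Gironella and Moreno~\cite{BGM} found examples in all dimensions among the contact structures of Bourgeois~\cite{Bo} on products $V\times T^2$; see Zhou~\cite{Zh} for the recent state of filling obstructions. Combined with~\cite{DG}, the results of \cite{BGM} cover the products $T_{A'}\times T^{2n-2}$ with $A'\in\SL_2(\Z)$. For a general symplectic monodromy there is no torus factor, and to our knowledge not even one weakly fillable contact structure on $T_A$ was known. We extend the theorem of Ding and Geiges to all these bundles.

\begin{thm}\label{main}
Let $n\geq2$, and let $A\in\SL_{2n}(\Z)$ be symplectic.

{\rm (a)} The hyperplane field tangent to the fibres of $T_A$ is a $C^0$--limit of weakly fillable contact structures.

{\rm (b)} There are infinitely many pairwise non-isotopic contact structures on $T_A$, all homotopic as almost contact structures, that are weakly, but not strongly fillable.
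\end{thm}

For other examples of, and obstructions to, contact approximations of foliations in high dimensions see~\cite{GY}. We pass from (a) to (b) by a surgery that is not tied to torus bundles.

\begin{thm}\label{surgery}
Let $(M,\xi)$ be a closed contact manifold of dimension at least~$5$, and let $T\subset M$ be an embedded oriented $2$--torus with $\langle c_1(\xi),T\rangle=0$. Then there is a contact structure $\xi_T$ on $M$, homotopic to $\xi$ as an almost contact structure, such that for every $a\in H^2(M;\R)$:

{\rm (a)} if $\langle a,T\rangle>0$ and $\xi$ has a weak filling of class $a$, then so does $\xi_T$;

{\rm (b)} if $\langle a,T\rangle=0$, then $\xi_T$ has no weak filling of class~$a$.
\end{thm}

In \cite{BGMZ,Zh}, strong fillability is destroyed by a connected sum with a non-fillable sphere, but this obstructs weak fillings as well. The point of Theorem~\ref{surgery} is that weak fillings survive.

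\begin{cor}
Let $W$ be a weak filling of $(M,\xi)$, where $\dim M\geq5$. Suppose that some map $T^2\to M$, on which $c_1(\xi)$ vanishes, represents a non-zero class in $H_2(W;\R)$. Then $M$ carries a weakly, but not strongly fillable contact structure. For instance, $S^2\times S^{2n-1}$ does for every $n\geq2$.
\end{cor}

\begin{proof}
Perturb the map to an embedding, and add a small closed form to the symplectic form so that the torus has non-zero area. Orient the torus accordingly and apply Theorem~\ref{surgery}. For the example take $W=D^*S^2\times D^{2n-2}$.
\end{proof}

\begin{rem}
(1) The hypothesis on $A$ cannot simply be dropped. If $A\in\SL_4(\Z)$ has characteristic polynomial $x^4+x+1$, then no eigenvalue and no product of two eigenvalues equals~$1$. So $H^2(T_A;\R)=0$, and weak fillability on $T_A$ implies strong fillability.

(2) The structures in Theorem~\ref{main}(b) are distinguished up to isotopy only, whereas the $\zeta_k$ are pairwise nondiffeomorphic. We do not decide whether the structures in part (a) are strongly fillable.

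(3) Fillings are not assumed to be semipositive. As in~\cite{BGM}, this generality requires abstract perturbations for holomorphic spheres. They enter only through Proposition~\ref{virtual}.
\end{rem}

\section{Preliminaries}

We collect the known results on which the proofs rely. Homology and cohomology have real coefficients.

\begin{prop}[{\cite[Lemma~2.10]{MNW}}]\label{collar}
Let $(W,\omega)$ be a weak filling of $(M,\ker\alpha)$, and let $\eta$ be a closed $2$--form on $M$ representing its class. Then $\omega$ extends to a symplectic form on $W\cup([0,\infty)\times M)$ that equals $\eta+d(r\alpha)$ for large $r\in[0,\infty)$.
\end{prop}

A {\it Giroux domain} in $(M,\xi)$ is a compact submanifold $G=F\times S^1$ of codimension zero near which $\xi$ has an $S^1$--invariant contact form $\beta+f\,dx$, where $x\in S^1=\R/2\pi\Z$, and $f$ vanishes transversely along $\partial F$ and nowhere else on~$F$. The {\it blow-down} of $M$ along $G$ is obtained by deleting the interior of $G$ and collapsing the circles in the boundary, with $\sqrt{2|f|}\,e^{ix}$ as the new normal coordinate. The contact form descends to the blow-down.

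\begin{prop}[{\cite[Thm.~6.1; Thm.~5.1 in the arXiv version]{MNW}}]\label{cap}
Let $(W,\omega)$ be a weak filling of $(M,\xi)$, and let $G=F\times S^1\subset M$ be a Giroux domain on which $\omega$ is exact. Then $W\cup_G(F\times D^2)$ has a symplectic form that makes it a weak filling of the blow-down of $M$ along~$G$.
\end{prop}

\begin{prop}\label{isotropic}
Let $T$ be an embedded $2$--torus in a contact manifold $(M,\xi)$ of dimension $2n+1\geq5$, with $\langle c_1(\xi),T\rangle=0$. Then $T$ is isotopic, inside any given neighbourhood, to an isotropic torus with trivial conformal symplectic normal bundle.
\end{prop}

Indeed, $\xi|_T$ is trivial, so there is an isotropic monomorphism from the tangent bundle of $T$ to~$\xi|_T$. It is homotopic to the inclusion through monomorphisms into $TM$, because the space of $2$--frames in $\R^{2n+1}$ is $2$--connected. Hence the existence $h$--principle for isotropic embeddings applies, see \cite[Thms.~7.11 and~7.16]{CE}. The normal bundle is trivial since its first Chern class vanishes.

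Next, let $X$ be a symplectic manifold with a tame almost complex structure. Let $\mathcal M$ be the space of stable holomorphic maps of genus zero, with two marked points, in a fixed homology class. Write $\ev_1,\ev_2\colon\mathcal M\to X$ for the evaluation maps.

\begin{prop}\label{virtual}
Let $O'\subset O$ be open subsets of~$X$. Suppose that $\ev_1$ is proper over $O$, and that the curves in $\ev_1^{-1}(O')$ are regular and have no non-trivial automorphisms. If $\theta\in H^*_c(O')$ maps to zero in $H^*_c(O)$, then
\[ \int_{\ev_1^{-1}(O')}\ev_1^*\theta\wedge\ev_2^*\kappa=0\quad\mbox{for all }\kappa\in H^*(X).\]
\end{prop}

This is Stokes' theorem in the polyfold theory of Hofer, Wysocki and Zehnder~\cite{HWZ}. Represent the classes by forms, with $\theta=d\mu$ and $\mu$ compactly supported in~$O$. Over a neighbourhood of the support of $\mu$, perturb $\mathcal M$ to an oriented weighted branched orbifold on which $\ev_1$ is still proper, without changing it over the support of~$\theta$. The integral of $d(\ev_1^*\mu\wedge\ev_2^*\kappa)$ over this orbifold is zero. In \cite{HWZ} the target is closed; this serves only to provide compactness, which here is a hypothesis. The theory is used in the same way in \cite[Section~7.2]{MNW} and~\cite{BGM}.

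Finally we recall the construction of Bourgeois~\cite{Bo}. Let $\alpha$ be a contact form on a compact manifold $V$ of dimension $2m+1\geq1$, possibly with boundary. For $\phi=\phi_1+i\phi_2\colon V\to\C$ define a function $b(\phi)$ by
\[ b(\phi)\,\alpha\wedge(d\alpha)^m=(\phi_1d\phi_2-\phi_2d\phi_1)\wedge(d\alpha)^m+m\,d\phi_1\wedge d\phi_2\wedge\alpha\wedge(d\alpha)^{m-1}.\]
We call $\phi$ a {\it Bourgeois function} if $b(\phi)>0$. The case $j=0$ of the following lemma is in \cite{MNW,LMN}.

\begin{lem}\label{bourgeois}
Let $\phi$ be a Bourgeois function and $\omega$ a closed $2$--form on~$V$. On $V\times\C$, with coordinate $w=x+iy$ on $\C$, set
\[ \alpha'=\alpha+\varepsilon\re(\phi\,dw),\qquad\omega'=\omega+dx\wedge dy.\]

{\rm (a)} The form $\alpha'$ is a contact form for every $\varepsilon>0$.

{\rm (b)} Let $j\in\{0,1\}$. Suppose that $\alpha\wedge\omega_\tau^m=\tau^jP_\tau$, where $P_\tau$ is polynomial in $\tau$ and positive for $\tau\in[0,1]$. Then the same is true of $\alpha'\wedge(\omega'_\tau)^{m+1}$ for small $\varepsilon>0$. The bound on $\varepsilon$ can be chosen uniformly for all forms $C^1$--close to $\alpha$ that satisfy the hypothesis.
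\end{lem}

\begin{proof}
With $\gamma=\re(\phi\,dw)=\phi_1dx-\phi_2dy$ we have
\[ \gamma\wedge d\gamma=(\phi_1d\phi_2-\phi_2d\phi_1)\wedge dx\wedge dy,\qquad(d\gamma)^2=2\,d\phi_1\wedge d\phi_2\wedge dx\wedge dy.\]
Therefore
\[ \alpha'\wedge(\omega'_\tau)^{m+1}=(m+1)\bigl[(1-\tau)\,\alpha\wedge\omega_\tau^m+\varepsilon^2\tau E_\tau\bigr]\wedge dx\wedge dy,\]
where
\[ E_\tau=(\phi_1d\phi_2-\phi_2d\phi_1)\wedge\omega_\tau^m+m\tau\,d\phi_1\wedge d\phi_2\wedge\alpha\wedge\omega_\tau^{m-1}.\]
Since $E_1>0$, this gives~(a). In (b), the bracket divided by $\tau^j$ is $(1-\tau)P_\tau+\varepsilon^2\tau^{1-j}E_\tau$. Choose $\tau_0<1$ with $E_\tau>0$ on $[\tau_0,1]$. On that interval the sum is positive for every~$\varepsilon$. On $[0,\tau_0]$ it is positive for small~$\varepsilon$. The uniformity follows because $P_\tau$ and $E_\tau$ depend continuously on the $1$--jet of~$\alpha$.
\end{proof}

\section{Contact surgery along a torus}

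Throughout this section $n\geq2$. On $\R^n\times\R^n\times\C$, with coordinates $(q,p,z)$, put
\[ \rho=\tfrac12|p|^2+\tfrac14|z|^2,\qquad\lambda=p\,dq+\tfrac12\im(\bar z\,dz).\]
For the complex structure $J$ with holomorphic coordinates $(p+iq,z)$ we have $\lambda=-d\rho\circ J$, so $\rho$ is strictly plurisubharmonic. Let $S_L=\{\rho=1,\ |q|<L\}$, with contact form~$\lambda$. The maps $(q,p,z)\mapsto(cq,p/c,z)$ preserve $\lambda$, so the $S_L$ with $L>0$ are all contactomorphic. The image of $\{q=0\}\cong S^{n+1}$ under a contact embedding of $S_L$ into a $(2n+1)$--manifold will be called a {\it belt sphere}.

For semipositive fillings, and so for $n=2$, the next statement is essentially a theorem of Ghiggini, Niederkr\"uger and Wendl \cite[Thm.~1.2(a)]{GNW}, who use holomorphic discs. To cover all fillings we use spheres, in the manner of McDuff~\cite{McD}, and localise them by an area estimate.

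\begin{prop}\label{belt}
If $N\subset Y$ is a belt sphere and $W$ is a weak filling of $Y$, then $[N]=0$ in $H_{n+1}(W)$.
\end{prop}

\begin{proof}
Fix an area form on $\CP=\C\cup\{\infty\}$ that is standard on $\{|z|\leq3\}$, and give $\C^n\times\CP$ the product K\"ahler structure. By the monotonicity lemma there is a positive integer $d$ with the following property: a non-constant holomorphic curve that passes through the centre of a ball of radius $1/2$, and is proper in that ball, has area greater than $\mathrm{area}(\CP)/d$ there. Put $L=d+2$.

(i) {\it A partial compactification.} Regard $S_{L+1}$ as a neighbourhood of $N$ in~$Y$. Choose a contact form $\alpha$ on $Y$ that equals $\lambda$ on~$S_L$. Since $H^2(S_{L+1})=0$, the class of the filling has a representative $\eta$ that vanishes on~$S_L$. The Liouville flow identifies $((0,\infty)\times S_L,r\alpha)$ with $(\{|q|<L,\ \rho>0\},\lambda)$. On $[1/4,2]\times Y$ choose an almost complex structure $J$ that is compatible with $d(r\alpha)$, is standard over $S_L$, and preserves the contact structure on $\{1\}\times Y$.

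By Proposition~\ref{collar} and a rescaling, $W$ extends to a symplectic manifold $\widehat W$ with an end $[1/4,\infty)\times Y$ on which the form is $\eta/K+d(r\alpha)$. We take $K$ so large that this form tames $J$, and extend $J$ to a tame structure on $W_1=\widehat W\setminus\{r>1\}$. The boundary of $W_1$ is strictly $J$--convex. Extend $\rho$ to a function near $\partial W_1$ that has $\partial W_1$ as its regular level $\{\rho=1\}$. Let $U=\{1<\rho<1+\delta\}$, $\delta<1$, be an outer collar so thin that the levels of $\rho$ in it are strictly $J$--convex. Set
\[ E=\{|q|<L,\ \rho>1/4\}\subset\C^n\times\CP,\qquad X=W_1\cup U\cup E.\]
On $E\cap(W_1\cup U)$ we have $|z|<3$, so $X$ is a symplectic manifold with a tame almost complex structure. The complex hypersurface $D=\{z=\infty\}$ is closed in $X$, and $X\setminus D\subset\widehat W$ as a smooth manifold. Let $\mathcal M$ be the space of two-pointed stable spheres in the class of $\{(q,p)\}\times\CP$, where $|p|$ is large.

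(ii) {\it Compactness.} Let $u\colon\Sigma\to X$ belong to $\mathcal M$, and put $\Sigma_+=u^{-1}(X\setminus W_1)$. There are no non-constant spheres in $D$, and $u\cdot D=1$. So the non-constant components meet $D$ in a single point, and $u^{-1}(D)$ is connected. On a component of $\Sigma_+$ that misses $u^{-1}(D)$, the function $\rho\circ u$ would have an interior maximum. By $J$--convexity this would force $u$ to be constant. Hence $\Sigma_+$ is connected.

Let $O=\{|q|<1,\ 3<|z|\leq\infty\}\subset E$, and suppose that $\ev_1(u)=(q_1,p_1,z_1)\in O$. We claim that
\[ u(\Sigma_+)\subset E\cap\{|(q,p)-(q_1,p_1)|<d\}.\]
Otherwise, by connectedness, $u(\Sigma_+)\cap E$ contains points at which this distance takes the values $1,\ldots,d$. Since $\rho>1$ at these points, the open balls of radius $1/2$ around them lie in~$E$. They are disjoint, so the area of $u$ exceeds that of $\CP$, which is absurd.

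By the claim and Gromov compactness, $\ev_1$ is proper over~$O$. Let $O'=O\cap\{|p|>d+2\}$. If $\ev_1(u)\in O'$, then $\rho\circ u>2$ on~$\Sigma_+$. So $\Sigma_+$ is closed, and $\Sigma_+=\Sigma$. Thus $u$ is the sphere $\{(q_1,p_1)\}\times\CP$, with a ghost component if the marked points have the same image. These curves are regular and have no automorphisms, and $\ev_1^{-1}(O')=O'\times\CP$.

(iii) {\it Conclusion.} Let $\kappa\in H^{n+1}(\widehat W)$. Its restriction to $X\setminus D$ extends to $X$, because $H^{n+2}(X,X\setminus D)\cong H^n(D)=0$. Put $S=\{q=0,\ |p|=d+3\}\subset\C^n$. The set $\{q=0,\ |p|\leq d+3,\ \rho\geq1\}\subset E$ is a homology between $N$ and $S\times\CP$. Let $\theta\in H_c^{n+3}(O')$ be Poincar\'e dual to $S\times\{\infty\}$. As $O\cong\R^{2n+2}$ and $n\geq2$, we have $H_c^{n+3}(O)=0$. Proposition~\ref{virtual} now gives
\[ 0=\int_{O'\times\CP}\ev_1^*\theta\wedge\ev_2^*\kappa=\pm\langle\kappa,S\times\CP\rangle=\pm\langle\kappa,N\rangle.\qedhere\]
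\end{proof}

We now describe the manifold that will be glued in. Write points of $\C^n$ as $u+iv$. On $M_0=S^{2n-1}\times T^2$, with angular coordinates $x,y$ on $T^2$, consider
\[ \alpha_0=\tfrac12(u\,dv-v\,du)+(|u|^2-|v|^2)\,dx-2\langle u,v\rangle\,dy.\]
This is the form of Lemma~\ref{bourgeois} for the standard sphere, $\varepsilon=1$ and $\phi=\sum(u_j+iv_j)^2$. Here $d\phi$ is complex linear on the contact hyperplanes $\xi$, and $b(\phi)=4|\phi|^2+\|d\phi|_\xi\|^2>0$. By that lemma and Gray stability, $D^{2n}\times T^2$ is a weak filling of $(M_0,\ker\alpha_0)$. After scaling, $T^2$ has any prescribed positive area.

It was shown in \cite{BGM} that $M_0$ has no strong filling. We need an obstruction that persists when a neighbourhood of a torus is removed from~$M_0$. The idea of blowing down just one half of $M_0$ comes from~\cite{BGMZ}; compare the torsion cobordisms of~\cite{Zh}. Let
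\[ F=\{u+iv\in S^{2n-1}\colon|u|\leq|v|\}\times S^1_y.\]
Then $G=F\times S^1_x$ is a Giroux domain. Let $Y$ be the blow-down of $M_0$ along $G$; it contains a copy of~$\partial F$. Fix a unit vector $v_0$, and put
\[ Z=F\cap\{v=|v|\,v_0\}\cong D^n\times S^1.\]
Fix also a point $*\in S^{2n-1}$ with $v=0$.

\begin{lem}\label{model}
There is a belt sphere $N\subset Y$ that is disjoint from $\{*\}\times T^2$ and has intersection number $\pm1$ with~$\partial Z$.
\end{lem}

\begin{proof}
The formula for $\alpha_0$ is homogeneous of degree two in $(u,v)$, so on $(\C^n\setminus\{0\})\times T^2$ it defines the Liouville form of the symplectisation of~$M_0$. On $\{|u|\geq|v|\}$ introduce
\[ q=u/|u|,\quad h=\langle u,v\rangle,\quad p=hq-|u|\,v,\quad z=\sqrt{2(|u|^2-|v|^2)}\,e^{ix}.\]
Then $p\perp q$, and $\varrho=|u|^2$ satisfies $\varrho\,(\varrho-\frac12|z|^2)=|p|^2+h^2$. Thus
\[ \varrho=\tfrac14|z|^2+\bigl(\tfrac1{16}|z|^4+|p|^2+h^2\bigr)^{1/2}\]
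is a smooth positive function of $(p,h,z)\neq0$. It follows that $(q,y,p,h,z)$ identify the symplectisation of $Y$ with the complement of the zero section in $T^*Q\times\C$, where $Q=S^{n-1}\times S^1_y$. In particular $Y$ is an $S^{n+1}$--bundle over $Q$, and $\partial Z$ is a section of it.

Since $v\,du=-p\,dq+\frac12h\,d\varrho/\varrho$, the Liouville form is the member $\lambda_1$ of the family
\[ \lambda_s=p\,dq-2h\,dy+\tfrac12\im(\bar z\,dz)+\tfrac s2\,(dh-h\,d\varrho/\varrho),\quad s\in[0,1].\]
The differential of the last summand is divisible by $dh$, while $dy$ enters $d\lambda_s$ only through $dh\wedge dy$. So $(d\lambda_s)^{n+1}$ is independent of~$s$. Each $\lambda_s$ is homogeneous of degree one under $(p,h,z)\mapsto(cp,ch,\sqrt c\,z)$, and vanishes on the orbits of this action. Hence the $\lambda_s$ define a path of $T^2$--invariant contact structures on~$Y$. Gray's theorem yields an equivariant contactomorphism $\Phi\colon(Y,\ker\lambda_1)\to(Y,\ker\lambda_0)$ isotopic to the identity.

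The form $\lambda_0$ is the canonical one on $T^*Q\times\C$, so every fibre of $Y\to Q$ is a belt sphere for $\ker\lambda_0$. The $T^2$--orbit $\Phi(\{*\}\times T^2)$ projects to a circle in $Q$, so it misses some fibre. Let $N$ be the preimage of that fibre under~$\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{surgery}]
Let $\dim M=2n+1$. The first Chern class of $M_0$ vanishes, since that of its filling does. By Proposition~\ref{isotropic} we may assume that $T$ is isotropic, and we can isotope $\{*\}\times T^2$ to an isotropic torus $T_0\subset M_0$ disjoint from $G$ and~$N$. Both tori have trivial conformal symplectic normal bundle.

Join $T$ to $T_0$, matching their orientations, by a thin handle $T^2\times D^1\times D^{2n-1}$ attached to the top of $(M\sqcup M_0)\times[0,1]$. This is Weinstein's construction~\cite{We}, with the product of $T^*T^2$ and the $(2n-2)$--dimensional $1$--handle as the model. It is also the case $D^*T^2\times D^{2n-4}$ of Avdek's Liouville connected sum~\cite{Av}. We obtain a Liouville cobordism $(C,\lambda_C)$ from $M\sqcup M_0$ to a contact manifold $(M',\xi_T)$. The latter contains $M_0\setminus\nu T_0$, where $\nu T_0$ is a tubular neighbourhood disjoint from $G$ and~$N$.

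Up to isotopy, $\nu T_0$ is the product of a hemisphere with $T^2$, so $D^{2n}\times T^2$ is a collar on~$\nu T_0$. Therefore
\[ C\cup_{M_0}(D^{2n}\times T^2)\cong M\times[0,1]\]
relative to the lower boundary. We use this to identify $M'$ with~$M$. The symplectic forms on the two pieces determine almost complex structures that agree up to homotopy along~$M_0$. The resulting almost complex structure on $M\times[0,1]$ gives a homotopy of almost contact structures from $\xi$ to~$\xi_T$.

(a) Let $W$ be a weak filling of $(M,\xi)$ of class $a$, with $\langle a,T\rangle>0$. Regard $a$ as a class on $M\times[0,1]$. Represent it on $C$ by a form $\eta$ that is pulled back from the boundary on a collar of $M\sqcup M_0$. As $H_2(M_0)$ is generated by $T_0$, which is homologous to $T$, the restriction $a|_{M_0}$ is the class of a weak filling $W_0$ of~$M_0$. For large $K$ the form $\eta+K\,d\lambda_C$ is symplectic on $C$ and dominates~$\xi_T$. By Proposition~\ref{collar} we can glue it to the extension of $W\sqcup W_0$ at the level $r=K$. This gives a weak filling of $\xi_T$ of class~$a$.

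(b) Suppose that $(W,\omega)$ is a weak filling of $(M',\xi_T)$ whose class vanishes on~$T$. The second homology of $M_0\setminus\nu T_0\cong D^{2n-1}\times T^2$ is generated by a torus homologous to $T$, so $\omega$ is exact on~$G$. By Proposition~\ref{cap}, $W'=W\cup_G(F\times D^2)$ is a weak filling of a contact manifold that contains $Y\setminus\nu T_0$, and with it $N$ and~$\partial Z$. By Lemma~\ref{model}, the belt sphere $N$ has intersection number $\pm1$ with the relative cycle $Z\times\{0\}\subset W'$. So $[N]\neq0$ in $H_{n+1}(W')$, contradicting Proposition~\ref{belt}.
\end{proof}

\section{Proof of the main result}

Let $A\in\SL_{2n}(\Z)$ be symplectic. The $A$--invariant alternating forms make up a subspace defined over $\Q$, and nondegeneracy is an open condition. So we may assume that the invariant form $\omega$ is rational. Most of the work goes into the following existence statement, whose proof we postpone.

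\begin{prop}\label{key}
On $T_A$ there are contact structures dominated by $\omega$ and arbitrarily $C^0$--close to $\ker dt$.
\end{prop}

The fillings are found, as in~\cite{DG}, by factorising the monodromy.

\begin{prop}\label{fill}
For every nondegenerate rational $A$--invariant form $\omega$ there is a compact symplectic manifold with oriented boundary $T_A$ whose symplectic form restricts to $\omega$ on~$T_A$.
\end{prop}

\begin{proof}
For $n=1$ this is a special case of a theorem of Eliashberg \cite[Thm.~3.1]{El04}: any closed $2$--form on a surface bundle over $S^1$ that is positive on the fibres is the boundary restriction of a symplectic form on a compact $4$--manifold.

In general, call an automorphism $B$ of $(\Z^{2n},\omega)$ {\it elementary} if $B=B'\oplus\mathrm{id}$ for an $\omega$--orthogonal splitting $\Z^{2n}=P\oplus P^\perp$ with $P$ of rank two. Then $T_B=T_{B'}\times T^{2n-2}$ has a product filling. Suppose that $A=B_1\cdots B_r$ with elementary factors. Take the flat $T^{2n}$--bundle over a disc with $r$ holes that restricts to $T_A$ over the outer boundary and to $T_{B_i}$ around the holes. The sum of $\omega$ and an area form on the base is symplectic. Gluing in the fillings of the $T_{B_i}$, by the neighbourhood theorem for hypersurfaces, gives the required manifold.

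It remains to show that the group $\Gamma$ generated by the elementary automorphisms contains every automorphism~$A$. By the normal form for integral alternating forms, we can scale $\omega$ so that it is integral and $\omega(e,f)=1$ for some $e,f\in\Z^{2n}$. Then $\Z^{2n}=P\oplus P^\perp$, where $P=\langle e,f\rangle$. By induction on $n$, the automorphisms of $P^\perp$ lie in~$\Gamma$. Write $t_v(\mathbf x)=\mathbf x+\omega(v,\mathbf x)v$. For $u\in P^\perp$ the transvection $t_{e+u}$ is elementary, because $\omega(e+u,f)=1$. So $\Gamma$ contains
\[ E_u=t_{e+u}t_e^{-1}t_u^{-1}\colon\ \mathbf x\mapsto\mathbf x+\omega(e,\mathbf x)u+\omega(u,\mathbf x)e.\]

Use $\SL(P)$ to move $Ae$ to a vector $kf+v$ with $v\in P^\perp$. Since $\omega(Ae,Af)=1$, there is $u\in P^\perp$ with $\omega(u,v)$ prime to~$k$. Applying $E_u$ makes the $P$--component primitive. Then $\SL(P)$ takes the vector to some $f+v'$, the map $E_{-v'}$ takes this to $f$, and $\SL(P)$ takes $f$ to~$e$. Thus we may assume that $Ae=e$. Then $Af=f+le+u'$ with $u'\in P^\perp$, and $t_e^{-l}E_{-u'}A$ fixes both $e$ and~$f$. So it is an automorphism of~$P^\perp$.
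\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}, given Proposition~\ref{key}]
Part (a) follows from Propositions \ref{key} and~\ref{fill}.

For (b), fix a contact structure $\xi$ dominated by~$\omega$. Projection along $\ker\omega$ identifies $\xi$, up to homotopy of symplectic structures, with the tangent bundle along the fibres. So $c_1(\xi)$ vanishes on a fibre.

The space of $A$--invariant alternating forms has dimension at least~$n$. This is clear for diagonalisable elements of $\Sp_{2n}(\C)$, which are dense, and the dimension is upper semicontinuous. Since $n\geq2$, there is a rational invariant form $\sigma$ that is not a multiple of~$\omega$. Then $\sigma(e,\cdot)$ and $\omega(e,\cdot)$ are linearly independent for some $e\in\Q^{2n}$. Choose $f,g\in\Q^{2n}$ with
\[ \omega(e,f)=0,\quad\sigma(e,f)=-1,\quad\omega(e,g)=1,\quad\sigma(e,g)=0.\]
Let $\Theta_k$ be the linear $2$--torus in a fibre with oriented tangent plane $\langle e,kf+g\rangle$, and let $\xi_k=\xi_{\Theta_k}$ be given by Theorem~\ref{surgery}. No $\xi_k$ is strongly fillable, and all are homotopic to~$\xi$.

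There is $k_0$ such that $\omega+\sigma/j$ is nondegenerate and dominates $\xi$ for all $j\geq k_0$. By Proposition~\ref{fill}, its cohomology class $a_j$ is the class of a weak filling of~$\xi$. The number $\langle a_j,\Theta_k\rangle$ is a positive multiple of $1-k/j$. Hence, for $j>k\geq k_0$, the structure $\xi_k$ has a weak filling of class $a_j$, and $\xi_j$ has none. So the $\xi_k$ with $k\geq k_0$ are weakly fillable and pairwise non-isotopic.
\end{proof}

We turn to Proposition~\ref{key}. An iteration of the Bourgeois construction needs a flag of subtori, and in general $A$ preserves no such flag. We shall cut $T_A$ into pieces $T^{2n}\times[0,1]$ and use a different flag on each. The flags of adjacent pieces will agree modulo a circle subgroup, and on the common boundary all data will be invariant under that circle.

A {\it frame} is a system $\mathbf w=(w_1,\ldots,w_n)$, $w_j=x_j+iy_j$, of rational linear coordinates on $\R^{2n}$ with $\omega=\sum dx_j\wedge dy_j$. Write $\mathbf w\to\mathbf w'$ if, for some constants $c_j$,
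\[ x_1'=-y_1\qquad\mbox{and}\qquad w_j'=w_j+c_jy_1\quad(j\geq2).\]

\begin{lem}\label{frames}
Any two frames are joined by a chain $\mathbf w\to\cdots\to\mathbf w'$.
\end{lem}

\begin{proof}
The group $\Sp_{2n}(\Q)$ acts transitively on frames by substitution. Write $\mathbf v=(w_2,\ldots,w_n)$, and $\omega'$ for the standard form in these variables. Consider the substitution $S(x_1,y_1,\mathbf v)=(-y_1,x_1,\mathbf v)$ and the group $H$ of rational symplectic substitutions
\[ (x_1,y_1,\mathbf v)\mapsto(x_1,\ y_1+\omega'(\mathbf v,\mathbf c)+c_0x_1,\ \mathbf v+x_1\mathbf c).\]
We have $\mathbf w\to hS\mathbf w$ for every $h\in H$. Since $S^4=1$, the products of elements $hS$ make up the group generated by $H$ and~$S$.

This group is transitive on non-zero vectors of~$\Q^{2n}$. Indeed, with $H$ and $S$ we can first achieve $x_1\neq0$, and then pass successively to $(x_1,-1,0)$, $(1,x_1,0)$ and $(1,0,0)$. The group also contains all transvections along the $y_1$--axis. So it contains all symplectic transvections, and these generate $\Sp_{2n}(\Q)$.
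\end{proof}

Bourgeois functions on closed manifolds come from the open books of Giroux and Mohsen~\cite{Gi02}. We need them with boundary conditions, and so return to the approximately holomorphic methods behind that result.

Let $(V,\alpha)$ be a compact contact manifold of dimension $2m+1$, with Reeb field~$R$. If $V$ has boundary, regard it as a domain in a slightly larger manifold. Choose a compatible complex structure $J$ on $\xi=\ker\alpha$, and let $g=\alpha^2+d\alpha(\cdot,J\cdot)$ be the associated metric. For $k\geq1$, all norms and distances refer to the metric~$kg$. For $s\colon V\to\C$ put $\nabla s=ds-ik\,s\,\alpha$. Split $\nabla s|_\xi=\partial s+\bar\partial s$ into its complex linear and antilinear parts, and let $js=(s,\partial s)$. This is a section of a complex vector bundle of rank $m+1$. Evaluating the definition of $b$ on $R$ and a unitary basis of $\xi$ gives
\[ b(s)=\im(\bar s\,ds(R))+k\,(|\partial s|^2-|\bar\partial s|^2),\]
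and hence
\begin{equation}\label{ineq}
b(s)/k\geq|js|^2-|\bar\partial s|^2-k^{-1/2}|s|\,|\nabla s|.
\end{equation}
A sequence $s=s_k$ is {\it approximately holomorphic} if $|s|$, $|\nabla s|$, $|\nabla^2s|$ and $k^{1/2}|\bar\partial s|$ are bounded independently of~$k$.

The next lemma is a form of Donaldson's transversality theorem~\cite{Do}, which was adapted to contact manifolds by Ibort, Mart\'{\i}nez-Torres and Presas~\cite{IMP}. We include a short proof of the version we need. It combines a dimension count for jets, as in Auroux~\cite{Au}, with the Lov\'asz local lemma~\cite[Chapter~5]{AS}: if each of finitely many events has probability at most $P$ and is mutually independent of all but at most $D$ of the others, and $eP(D+1)\leq1$, then with positive probability none of them occurs.

\begin{lem}\label{transverse}
Given an approximately holomorphic sequence $s$ and $\delta>0$, there are $\eta>0$ and an approximately holomorphic sequence $s'$ such that, for large $k$,
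\[ |s'-s|+|\nabla(s'-s)|\leq\delta\quad\mbox{and}\quad|js'|\geq\eta\quad\mbox{on }V.\]
\end{lem}

\begin{proof}
Below, $c$ and $C$ denote positive constants that may depend on $s$ and $\delta$, but not on $k$ or on the parameters $r$ and~$\eta$.

Around each $p\in V$ take Darboux coordinates $(\mathbf z,h)\in\C^m\times\R$, with uniform size and bounds, such that $\alpha=dh+\frac12\im(\bar{\mathbf z}\cdot d\mathbf z)$ and $J=i$ at~$p$. Put
\[ \sigma_{p,0}=e^{ikh-k(|\mathbf z|^2+h^2)/4},\qquad\sigma_{p,l}=\sqrt k\,z_l\,\sigma_{p,0}\quad(1\leq l\leq m),\]
and extend these by a cut-off function independent of~$k$. Near $p$ we have $\nabla\sigma_{p,0}=-\frac k2(\bar{\mathbf z}\cdot d\mathbf z+h\,dh)\,\sigma_{p,0}$. It follows that the $\sigma_{p,l}$ are approximately holomorphic, with all four quantities bounded by $Ce^{-c\,\mathrm{dist}(p,\cdot)^2}$. For large $k$, the jets $j\sigma_{p,0},\ldots,j\sigma_{p,m}$ form a basis at each point of the unit ball $B_p\subset V$ around $p$, with determinant at least $c$ in absolute value.

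Let $\Lambda\subset V$ be a maximal $1$--separated set. A ball of radius $r\geq1$ contains at most $Cr^{2m+1}$ points of~$\Lambda$. Set
\[ s'=s+\sum_{p\in\Lambda}\sum_{l=0}^ma_{p,l}\,\sigma_{p,l},\]
where the vectors $a_p\in\C^{m+1}$ are independent and uniformly distributed in a ball around~$0$. If the radius of that ball is a small multiple of $\delta$, then every outcome is approximately holomorphic, with uniform bounds, and satisfies the first inequality.

For $p\in\Lambda$, define $s'_p$ like $s'$, but summing only over the points of $\Lambda$ within distance $r$ of~$p$. Then $|js'-js'_p|\leq Ce^{-cr^2}$ on~$B_p$. Let $\mathcal E_p$ be the event that $|js'_p|<2\eta$ somewhere on~$B_p$. The function $|js'_p|$ is $C$--Lipschitz. So $\mathcal E_p$ implies that $|js'_p|<C\eta$ at some point of a fixed $\eta$--net in $B_p$ with at most $C\eta^{-2m-1}$ points. At a given point this has probability at most $C\eta^{2m+2}$, as one sees by fixing all coefficients except~$a_p$. Thus $\mathcal E_p$ has probability at most~$C\eta$. It is mutually independent of the events $\mathcal E_{p'}$ with $\mathrm{dist}(p,p')>2r$, that is, of all but $Cr^{2m+1}$ of them.

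Take $\eta=r^{-2m-2}$, with $r$ so large that the local lemma applies and $Ce^{-cr^2}\leq\eta$. Some outcome avoids every $\mathcal E_p$, and for it $|js'|\geq\eta$ on all of~$V$.
\end{proof}

\begin{lem}\label{relative}
Let $(V,\alpha)$ be as above, with $m\geq1$. Let $\pi\colon\partial V\to N$ be a submersion to a closed contact manifold $(N,\alpha_N)$ of dimension $2m-1$. (None of these manifolds need be connected.) Suppose that on a collar $[0,t_0)\times\partial V$
\[ \alpha=\pi^*\alpha_N+t\,\vartheta,\]
where $\vartheta$ is a closed $1$--form on~$\partial V$. Then there are Bourgeois functions $\psi$ on $N$ and $\phi$ on $V$ with $\phi=\psi\circ\pi$ on a smaller collar.
\end{lem}

\begin{proof}
Lemma~\ref{transverse} provides an approximately holomorphic sequence $\psi$ on $N$ with $|j\psi|\geq2\eta_0>0$. By~\eqref{ineq}, it consists of Bourgeois functions for large~$k$. We omit $\pi$ from the notation.

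By the contact condition, $\vartheta$ does not vanish on the fibres of~$\pi$. Let $\partial_\vartheta$ be the vertical vector field with $\vartheta(\partial_\vartheta)=1$, and lift $TN$ to~$\ker\vartheta$. On the collar, $R$ is the lift of the Reeb field of $N$, and
\[ \xi=\xi_N\oplus\langle\partial_t,\ \partial_\vartheta-tR\rangle.\]
Choose $J$ on $V$ so that near $\partial V$ it is the given structure on $\xi_N$ and $J\partial_t=\partial_\vartheta-tR$. Let $s=e^{-kt^2/2}\psi$, cut off inside this region by a function of $t$ independent of~$k$. Near $\partial V$,
\[ \nabla s=e^{-kt^2/2}\,\nabla^N\psi-kt\,s\,(dt+i\vartheta),\]
where $\nabla^N=d-ik\alpha_N$. The form $dt+i\vartheta$ is complex linear on~$\xi$. On the second summand of $\xi$, the first term has norm at most $Cte^{-kt^2/2}\leq Ck^{-1/2}$. Hence $s$ is approximately holomorphic. On $V_k=\{\sqrt k\,t\leq1\}$ we have $|js|\geq e^{-1/2}|j\psi|\geq\eta_0$.

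Apply Lemma~\ref{transverse} to $s$ and a small $\delta$, to get $s'$ and~$\eta$. Let $\chi\colon[0,1]\to[0,1]$ be a fixed smooth function that equals $0$ near $0$ and $1$ near~$1$. Let $f$ be a function on $[0,1]$ that is $\delta$--close to $e^{-x^2/2}$ in the $C^1$--norm, agrees with it near $1$, and equals $1$ near~$0$. Define
\[ \phi=f(\sqrt k\,t)\,\psi+\chi(\sqrt k\,t)\,(s'-s)\ \mbox{ on }V_k,\qquad\phi=s'\ \mbox{ elsewhere}.\]
On $V_k$ we have $|\phi-s|+|\nabla(\phi-s)|\leq C\delta$, with $C$ independent of $\delta$ and~$k$. So there $|j\phi|\geq\eta_0-C\delta$ and $|\bar\partial\phi|\leq C\delta+O(k^{-1/2})$. Outside $V_k$ we have $|j\phi|\geq\eta$ and $|\bar\partial\phi|=O(k^{-1/2})$. Fix $\delta$ with $3C\delta<\eta_0$. Then \eqref{ineq} gives $b(\phi)>0$ for large~$k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
Let $(X,\omega)$ be a closed symplectic manifold of dimension~$2m$, and $\beta_t$ a path of $1$--forms on~$X$. Put $\Omega=(1-\tau)\omega+\tau\,d\beta_t$. Call the path {\it positive} if
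\[ \dot\beta_t\wedge\beta_t\wedge\Omega^{m-1}>0\quad\mbox{for all $t$ and all }\tau\in[0,1].\]
Write $\alpha$ for the path regarded as a $1$--form on the product of $X$ with the $t$--interval. For a constant $c$ we have
\begin{equation}\label{tilt}
(c\,dt+\alpha)\wedge\omega_\tau^m=dt\wedge\bigl(c\,\Omega^m+m\tau\,\dot\beta_t\wedge\beta_t\wedge\Omega^{m-1}\bigr).
\end{equation}
Taking $c=0$, we see that positivity is precisely the hypothesis of Lemma~\ref{bourgeois}(b) with $j=1$. In particular, a positive path is a contact form.

(i) {\it The pieces.} By Lemma~\ref{frames} there is a chain $\mathbf w^0\to\cdots\to\mathbf w^l$ with $\mathbf w^l\circ A=\mathbf w^0$. We let it begin with four applications of $S$, so that $\mathbf w^4=\mathbf w^0$. Extend it to all $\nu\in\Z$ by $\mathbf w^{\nu+l}\circ A=\mathbf w^\nu$. For $1\leq m\leq n$, let $X^\nu_m$ and $N^\nu_m$ be the quotients of $T^{2n}$ by the subtori tangent to
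\[ \{w_1^\nu=w_2^\nu=\cdots=w_m^\nu=0\}\quad\mbox{and}\quad\{x_1^\nu=w_2^\nu=\cdots=w_m^\nu=0\},\]
respectively. Give $X^\nu_m$ the symplectic form $\sum_{j\leq m}dx^\nu_j\wedge dy^\nu_j$. Since $\mathbf w^\nu\to\mathbf w^{\nu+1}$, the torus $X^\nu_m$ is a circle bundle over both $N^\nu_m$ and~$N^{\nu+1}_m$. Pull-backs under these quotient maps will be suppressed. Put $\vartheta^\nu=dx_1^\nu+dy_1^\nu$.

By induction on $m$ we construct contact forms $\alpha^\nu_m$ on $N^\nu_m$ and positive paths $\beta^\nu_{m,t}$, $t\in[0,1]$, on $X^\nu_m$ such that
\begin{equation}\label{ends}
\beta^\nu_{m,t}=\begin{cases}\alpha^\nu_m-t\,\vartheta^\nu&\mbox{near }t=0,\\ \alpha^{\nu+1}_m+(1-t)\,\vartheta^\nu&\mbox{near }t=1.\end{cases}
\end{equation}
We also require that $\alpha^4_m=\alpha^0_m$, and that $A$ pull back the data with index $\nu+l$ to those with index~$\nu$.

For $m=1$ take $\alpha^\nu_1=dx_1^\nu$ and $\beta^\nu_{1,t}=(1-t)\,dx_1^\nu-t\,dy_1^\nu$. Then $\dot\beta\wedge\beta=dx_1^\nu\wedge dy_1^\nu$, and \eqref{ends} holds because $x_1^{\nu+1}=-y_1^\nu$.

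For the inductive step, apply Lemma~\ref{relative} to the disjoint unions of the $X^\nu_m\times[0,1]$ and of the~$N^\nu_m$. Here the indices $\nu$ and $\nu+l$ are identified by means of $A$, and $N^4_m$ is identified with~$N^0_m$. We obtain Bourgeois functions $\psi^\nu$ on $N^\nu_m$ and $\phi^\nu$ on $X^\nu_m\times[0,1]$, with $\phi^\nu=\psi^\nu$ near $t=0$ and $\phi^\nu=\psi^{\nu+1}$ near $t=1$. Write $w^{\nu+1}_{m+1}=w^\nu_{m+1}+c^\nu y_1^\nu$, and let $\chi$ be as in the preceding proof. Set
\begin{align*}
\alpha^\nu_{m+1}&=\alpha^\nu_m+\varepsilon\re(\psi^\nu\,dw^\nu_{m+1}),\\
\beta^\nu_{m+1,t}&=\bigl[\beta^\nu_{m,t}+\varepsilon\chi(t)\re(c^\nu\phi^\nu)\,dy_1^\nu\bigr]+\varepsilon\re(\phi^\nu\,dw^\nu_{m+1}).
\end{align*}
These forms satisfy \eqref{ends} and the two further requirements. Locally $N^\nu_{m+1}=N^\nu_m\times\C$ and $X^\nu_{m+1}=X^\nu_m\times\C$, with coordinate $w^\nu_{m+1}$ on~$\C$. So $\alpha^\nu_{m+1}$ is a contact form by Lemma~\ref{bourgeois}(a). The bracket is a path on $X^\nu_m$ that converges to $\beta^\nu_{m,t}$ in $C^1$ as $\varepsilon\to0$. By Lemma~\ref{bourgeois}(b), including its last sentence, the paths $\beta^\nu_{m+1,t}$ are positive for small~$\varepsilon$. This completes the induction.

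(ii) {\it Assembling the pieces.} For $m=n$, every $X^\nu_n$ is $(T^{2n},\omega)$, and by \eqref{ends} each path $\beta^\nu_n$ ends where the next begins. The paths with $\nu=0,1,2,3$ form a loop. Run through this loop $k$ times, and then through the paths with $4\leq\nu<l$. The resulting path has length $l_k=l+4(k-1)$. It extends to a continuous, piecewise positive path $\beta_t$, $t\in\R$, with $A^*\beta_{t+l_k}=\beta_t$.

Smooth this path by convolution in $t$ with a narrow non-negative kernel. This preserves the equivariance. It changes $\beta_t$ and $d\beta_t$ uniformly little, and replaces $\dot\beta_t$ by an average of nearby values. Since the positivity condition is linear in $\dot\beta_t$, the smoothed path is positive.

Now $\Omega^n>0$ for $\tau$ in some interval $[0,\tau_0]$. There the right-hand side of \eqref{tilt} is positive for every $c>0$. On $[\tau_0,1]$ it is positive for small~$c$. Only finitely many different segments and corners occur, up to the action of $A$, so the kernel and the constant $c>0$ can be chosen independently of~$k$. After rescaling $t$ we obtain the form
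\[ c\,l_k\,dt+\beta_{l_kt},\]
which descends to $T_A$ and defines a contact structure dominated by~$\omega$. For $t\in[0,1]$ the second summand is bounded independently of~$k$. So these contact structures converge to $\ker dt$ as $k\to\infty$.
\end{proof}

\end{document}
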